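\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Dh}{\mathcal{D}}
\newcommand{\Xh}{\mathcal{X}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Ch}{\mathcal{C}}
\newcommand{\Eh}{\mathcal{E}}
\newcommand{\Nh}{\mathcal{N}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\ff}{\mathrm{f}}
\newcommand{\tf}{\mathrm{t}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sel}{\mathrm{Sel}}
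\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Pf}{\mathrm{Pf}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\mot}{\mathrm{mot}}

\begin{document}
\title{A Kummer congruence for Tamagawa numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $F$ be any number field and $p$ an odd prime unramified in $F$. We show that
the class number formula for $F(\mu_p)/F$ is congruent modulo $p$, up to a sign
depending only on $p$ and the signature, to the product of the leading terms of
$\zeta_F$ at $-1,\dots,2-p$. The congruence is one of zeta elements, as
conjectured by Kato. It comes from comparing the Tamagawa number of a division
algebra with that of a torus.
\end{abstract}
\maketitle

\section*{Introduction}
By a theorem of Kummer, the relative class number of $\Q(\mu_p)$ satisfies
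\[ h^-\equiv\prod_{i=2,4,\dots,p-3}\tfrac12\,\zeta(1-i)\pmod p .\]
Kato \cite{Kato} conjectured a far-reaching generalization. The leading term of
an $L$-function, divided by a regulator, defines a zeta element in the
determinant of Galois cohomology. According to Bloch and Kato \cite{BK} it is an
integral generator. According to Kato, the generators of two lattices which are
isomorphic modulo $p^k$ are moreover congruent modulo $p^k$. For Tate motives
such statements come from cyclotomic elements when the field is abelian
(\cite{BG}, \cite{HK1}) and from $p$-adic $L$-functions when the values are
critical (\cite{DR}, \cite{Wiles}). See \cite{BKS} for explicit forms of the
conjecture and further evidence. Neither tool applies to a general number field.

Huber and Kings \cite{HK} deduced the Bloch--Kato formula for a torus from its
classical Tamagawa number. They asked for a similar relation for other reductive
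groups, and pointed to the norm one group of a division algebra. The present
article connects these two cases. Let $F$ be a number field, $p$ an odd prime,
$K=F(\mu_p)$, $n=[K:F]$, and $w$ the number of $p$-power roots of unity in $K$.
Assume that each prime of $F$ above $p$ has only one extension to $K$, which
holds if $p$ is unramified in $F$. The main result, Theorem \ref{main}, says that
the zeta element of $\Z_p(2)\oplus\dots\oplus\Z_p(n)$ over $F$ is congruent
modulo $w$ to the zeta element of the norm one torus of $K/F$, up to a sign
depending only on $n$ and the signature. There is no condition on the Galois
group, the signature, the class number or the $\mu$-invariant. The congruence
contains the $p$-part of the Bloch--Kato formula for this sum of Tate motives.
It also determines the leading $p$-adic digit of the zeta value, about which
that formula says nothing.

Section \ref{sect1} is topological. The group $\mu_w$ acts on a compact
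arithmetic manifold for a division algebra of degree $n$, and the fixed locus is
an arithmetic manifold for the torus. Hence their characteristic numbers are
congruent. If $p$ is irregular, all these numbers may vanish modulo $w$, so we
prove the congruence for a family of larger spaces, see Theorem \ref{smith}. In
Section \ref{sect2} we identify the two fundamental classes with the two zeta
elements. The larger spaces supply a Kolyvagin system, which lets us divide by
the order of the class group.

Several ideas are borrowed. The link between division algebras and regulators is
Borel's \cite{Borel}. Brown \cite{Brown} used torsion in symplectic groups to
relate critical zeta values of totally real fields to class numbers. Venkatesh
\cite{Ve} related the cohomology of inner forms of $\SL_n$ to Galois cohomology
through $K$-theory and primes $q\equiv1\bmod p^N$. The choice of auxiliary primes
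follows Mazur and Rubin \cite{MR}, and the use of determinants follows Burns and
Sano \cite{BS}. The result falls short of Kato's full conjecture for Tate
motives, see Remark \ref{limits}.

\section{A congruence between arithmetic manifolds}\label{sect1}

\subsection{Notation}\label{notation}
Let $F$ be a number field with $r_1$ real and $r_2$ complex places, $p$ an odd
prime and $K=F(\mu_p)\subset\bar F$. Put $\Delta=\Gal(K/F)$ and $n=\#\Delta$. We
suppose $n\geq2$. Note that $n<p$, and that $n$ is even if $r_1>0$. Let
$w=\#\mu_{p^\infty}(K)$. The Teichm\"uller character $\omega:\Delta\to\Z_p^*$ is
congruent modulo $w$ to the cyclotomic character. We fix a generator
$(\zeta_{p^a})_a$ of $\Z_p(1)$ and use it to trivialize Tate twists.

\begin{assumption}\label{ass}
Every prime of $F$ above $p$ has only one extension to $K$.
\end{assumption}

\begin{example}
If $p$ is unramified in $F$, this holds with $n=p-1$ and $w=p$. It then also
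holds for the $k$-th layer of the cyclotomic $\Z_p$-extension of $F$, with
$w=p^{k+1}$.
\end{example}

The symbol $\pm$ stands for a sign depending only on $n,r_1,r_2$. The index $i$
runs through $2,\dots,n$. We order the infinite places $v$, real ones first, and
choose embeddings $\tau_v:\bar F\to\C$ inducing them. Let $I_v$ be the set of
all $i$ if $v$ is complex, and of all odd $i$ if $v$ is real. Put
$d_i=\#\{v:i\in I_v\}$. This is the rank of $K_{2i-1}(F)$. The norm of a finite
place $v$ is written $q_v$.

Choose a prime $\lambda\nmid p$ of residue characteristic $\ell>n[F:\Q]+1$ whose
Frobenius generates $\Gal(F(\mu_{p^\infty})/F)$. Let $S$ consist of $\lambda$,
the primes above $p$ and, if necessary, one more prime inert in $K$, so that
$\#S$ is even. Let $D$ be a division algebra of degree $n$ over $F$ with
invariant $1/n$ or $-1/n$ at each $v\in S$, split at all other places. Then $K$
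embeds into $D$. Fix an embedding and a maximal order $\Dh\supset\Oh_K$. Identify
$\Dh_v$ with $M_n(\Oh_v)$ for finite $v\notin S$, and $D_v$ with $M_n(F_v)$ for
$v\mid\infty$. Put
\[ G=\SL_1(D),\qquad T=\ker(N:\mathrm{Res}_{K/F}\mathbb G_m\to\mathbb G_m).\]

The residue field of $D_\lambda$ is that of $K_\lambda$. Reduction maps
$G(F_\lambda)$ onto its norm one group, with pro-$\ell$ kernel. This group is
cyclic of order
\[ \nu=(q_\lambda^n-1)/(q_\lambda-1),\]
and its Sylow $p$-subgroup is $C=\mu_w$. An $F$-embedding $\iota:K\to D$ is
\emph{normalized} if it induces the identity on the residue field at $\lambda$.

Let $N$ be an integer with $w^2\mid p^N$. Put $R=\Z/p^N$ and
$\Hh=\Gal(\bar F/F(\mu_{p^N}))$. The letter $Q$ denotes an ordered finite set of
primes $v\notin S$ with $q_v\equiv1\bmod p^N$. Let
$\Gamma_Q\subset\tilde\Gamma_Q$ be the groups of elements of $G(F)\cap\Dh[1/Q]$
whose reduction at $\lambda$ is trivial, respectively lies in $C$. By the choice
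of $\ell$ the group $\Gamma_Q$ is torsion free. By strong approximation
$\tilde\Gamma_Q/\Gamma_Q=C$. We omit the index $Q$ if it is empty.

\subsection{The spaces attached to the division algebra}
Let $\Xh=\prod_{v\mid\infty}\Xh_v$, where $\Xh_v$ is $\SL_n(\R)/\SO(n)$ or
$\SL_n(\C)/\SU(n)$, with a fixed orientation. Then
\[ \dim\Xh=nr_1+\sum_i(2i-1)d_i.\]
Let $A,U,U^-\subset\SL_n$ be the diagonal torus and the two triangular unipotent
groups. Let $\Lambda$ be the cocharacter group of $A$, and orient
$\af=\Lambda\otimes\R$. For $v\in Q$ the group $A(F_v)$ acts on $\af$ through
$\ord_v:A(F_v)\to\Lambda$.

\begin{defn}
Put $E_v=(G(F_v)\times\af)/A(F_v)$ and
\[ X_Q=\Gamma_Q\backslash\Big(\Xh\times\prod_{v\in Q}E_v\Big).\]
\end{defn}

The group $\Gamma_Q$ acts freely and properly. As $G$ is anisotropic, $X$ is a
closed manifold. If $Q'=Q\sqcup\{v\}$, then $E_v\to\af/\Lambda$ induces a fibre
bundle $X_{Q'}\to\af/\Lambda$. Since $\Gamma_{Q'}$ is dense in $G(F_v)$, its
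fibre over $0$ is
\begin{equation}\label{fibre}
\Gamma_Q\backslash\Big(\Xh\times\prod_{v'\in Q}E_{v'}\times G(\Oh_v)/A(\Oh_v)\Big),
\end{equation}
a profinite covering of $X_Q$. In particular all $X_Q$ are compact.

The space $E_v$ is covered by the charts
\begin{equation}\label{chart}
gU^-(\pf_v^k)U(\pf_v^k)\times\af,\qquad g\in G(F_v),\ k\geq1 .
\end{equation}
Normalize the invariant measure on $G(F_v)/A(F_v)$ so that $U^-(\pf_v)U(\pf_v)$
has mass $1$. Compact open sets then have mass in $\Z[1/q_v]$, so the measure can
be reduced to $R$. There the first factor of \eqref{chart} has mass $1$, and
$G(\Oh_v)/A(\Oh_v)$ has mass $\#\SL_n(\F_{q_v})/(q_v-1)^{n-1}=n!$. (This
reduction is Serre's invariant of $v$-adic manifolds \cite{Serre}.)

Thus $X_Q$ is locally the product of an oriented $\R^d$, $d=\dim\Xh+(n-1)\#Q$,
and a profinite set $B$ with an $R$-valued measure. We use sheaf cohomology. We
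have $H^d_c(\R^d\times B,R)=C^\infty(B,R)$, and $H^d_c$ is a cosheaf because $d$
is the cohomological dimension. So the local integrals glue to
\[ \int_{X_Q}:H^d(X_Q,R)\to R .\]
The group $C$ acts on $X_Q$, preserving orientation and measure.

\subsection{The spaces attached to the torus}
For $v\mid\infty$ let $\Delta_v\subset\Delta$ be the decomposition group and
$Y_v\subset\Z[\Delta/\Delta_v]$ the subgroup of degree zero. Choose
representatives $\sigma_1,\sigma_2,\dots$ of $\Delta/\Delta_v$. The
$[\sigma_j]-[\sigma_1]$ with $j>1$ form a basis of $Y_v$, which has $\#I_v$
elements. The map
\begin{equation}\label{dirichlet}
y\mapsto\Big(\sum_j\log|\tau_v\sigma_j(y)|^2\,[\sigma_j]\Big)_v
\end{equation}
identifies $T(F\otimes\R)$ modulo its maximal compact subgroup with
$\bigoplus_vY_v\otimes\R$. For an embedding $\iota:K\to D$, the set $\Xh^\iota$
of fixed points of $\iota(\zeta_p)$ is a torsor under this group. We orient it
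by the chosen bases.

\begin{lemma}\label{fixed}
Let $Z_Q\subset X_Q$ be the fixed locus of $C$.
\begin{enumerate}
\item $C$ acts freely on the complement of $Z_Q$.
\item $Z_Q$ is a closed oriented manifold. Each component has the form
$\Pi\backslash(\Xh^\iota\times\af^Q)$, where $\iota$ is a normalized embedding
with $\iota(\Oh_K)\subset\Dh[1/Q]$ and $\Pi=\iota^{-1}(\Gamma_Q)$ is free
abelian. We have $\iota^{-1}(\tilde\Gamma_Q)=\Pi\times C$. For $Q=\emptyset$ the
components correspond bijectively to the $\Gamma$-conjugacy classes of such
$\iota$.
\item For $Q'=Q\sqcup\{v\}$, the fibre over $0$ of $Z_{Q'}\to\af/\Lambda$ is a
covering of $Z_Q$ of degree $n!$.
\end{enumerate}
\end{lemma}
\begin{proof}
The stabilizer in $\tilde\Gamma_Q$ of a point of $\Xh\times\prod E_v$ injects
into $C$. If it is not trivial, it contains a unique element reducing to
$\zeta_p$. This element equals $\iota(\zeta_p)$ for a unique normalized $\iota$,
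because $\Delta$ is also the Galois group of the residue extension at $\lambda$.
We have $\iota(\Oh_K)\subset\Dh[1/Q]$, since $\zeta_p$ generates $\Oh_K$ away
from $p$ and $\Dh_v$ contains all integral elements for $v\mid p$. Hence
$\iota(C)\subset\tilde\Gamma_Q$.

All elements $\neq1$ of $\iota(C)$ are regular in $\iota(T)$, so they have the
same fixed points. In $\Xh$ these form $\Xh^\iota$. In $E_v$ they are the
$(g,x)$ with $g^{-1}\iota(T)g=A$, which form $n!$ copies of $\af$. This gives
(1) and (2). An element of order $p$ of $\SL_n(\Oh_v)$ with distinct eigenvalues
is diagonalizable over $\Oh_v$. It therefore has $n!$ fixed points on
$G(\Oh_v)/A(\Oh_v)$, which gives (3).
\end{proof}

\subsection{Characteristic numbers}\label{numbers}
Write $\Oh_{SQ}=\Oh_F[1/S,1/Q]$. The group $\tilde\Gamma_Q$ acts by left
multiplication on $\Dh\otimes\Oh_{SQ}$. Take the total \'etale Chern class of
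this representation \cite{Gro}, and extract the $n$-th root, which is possible
in a unique way as $n\in R^*$. We get classes
\[ c_i\in H^{2i}(\Spec\Oh_{SQ},\tilde\Gamma_Q;R(i)).\]
Over a field splitting $D$ they are the Chern classes of the standard
representation.

An element $\gamma\in\Hh$ defines a homomorphism $\Z\to\Hh$. Pulling back, we
write
\[ c_i=\bar c_i+\epsilon\,u_i(\gamma)\in H^{2i}(\Z\times\tilde\Gamma_Q,R),\qquad
u_i(\gamma)\in H^{2i-1}(\tilde\Gamma_Q,R),\]
where $\epsilon$ generates $H^1(\Z,\Z)$ and $\bar c_i$ does not depend on
$\gamma$. As $R$ is self-injective, $u_i(\gamma)$ is the same as a linear form
on homology. It is the composition of Soul\'e's map \cite{Soule}
\begin{equation}\label{soule}
H_{2i-1}(\tilde\Gamma_Q,R)\to H^1(\Oh_{SQ},R(i))
\end{equation}
with evaluation of cocycles at $\gamma$.

Similarly, each $\sigma\in\Delta$ is a character of $K^*$, with first Chern class
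$x_\sigma+\epsilon\,k_\sigma(\gamma)$. We choose the sign of $\epsilon$ so that
$k_\sigma(\gamma)$ sends $y$ to the value at $\gamma$ of the Kummer cocycle of
$\sigma(y)$. Restricting to the groups $\Pi$ we define
\[ u_i'(\gamma)=\sum_{\sigma\in\Delta}\omega(\sigma)^{i-1}k_\sigma(\gamma)
\in H^1(Z_Q,R).\]

For $v\in Q$ choose a decomposition group in $\Hh$ and a uniformizer $\varpi$.
Let $\tf_v$ be an element of inertia at which the Kummer cocycle of $\varpi$ has
value $1$. Let $\ff_v$ be a Frobenius element at which it has value $0$.

\begin{lemma}\label{local}
Let $v\in Q$. There are $C$-equivariant classes $a_1,\dots,a_n$ and
$b_1,\dots,b_n$ of degree one on $X_Q$, each family with sum zero, and classes
$y_{ij}$ of even degree, such that
\[ u_i(\tf_v)=\sum_jy_{ij}a_j,\qquad u_i(\ff_v)=\sum_jy_{ij}b_j.\]
The product $\mathbf a_v=a_1\cdots a_{n-1}$ is the pull-back of a fixed
generator of $H^{n-1}(\af/\Lambda,\Z)$. On each component of $Z_Q$ the pairs
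$(a_j,b_j)$ restrict, equivariantly, to the pairs
$(k_\sigma(\tf_v),k_\sigma(\ff_v))$ in some order.
\end{lemma}
\begin{proof}
Let $P$ be the profinite set of complete flags in $F_v^n$. Let $\mathcal R$ be
the ring of continuous functions $P\to F_v$, and $\mathcal R^\infty$ the subring
of locally constant ones. The ring of germs of $\mathcal R$ at a point is
henselian with residue field $F_v$. Hence
$\Spec\mathcal R\to\Spec\mathcal R^\infty$ is acyclic for constant torsion
sheaves, and the equivariant \'etale cohomology of $\Spec\mathcal R$ is
\[ H^*(\Gal(\bar F_v/F_v)\times\tilde\Gamma_Q,C^\infty(P,R)).\]
Over $\mathcal R$ the standard representation has the tautological equivariant
filtration, with line bundles $\mathcal L_j$ as quotients. Along $\tf_v$ and
$\ff_v$ write $c_1(\mathcal L_j)=x_j+\epsilon a_j$ and $x_j+\epsilon b_j$
respectively, and pull back by $E_v\to P$. The Whitney formula gives the two
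equations, where $y_{ij}$ is the $j$-th partial derivative of the $i$-th
elementary symmetric function at $(x_1,\dots,x_n)$. The sums vanish because
$\bigotimes\mathcal L_j$ is trivial.

By Kummer theory $a_j$ is the class of the $\Z$-torsor obtained from
$\mathcal L_j$ through $\ord_v$. On $E_v$ this torsor comes from the $j$-th
coordinate of $\af\to\af/\Lambda$. This identifies $\mathbf a_v$. Finally, a
fixed copy of $\af$ in $E_v$ maps to a flag stable under $\iota(K^*)$, whose
quotients are the characters $\sigma$.
\end{proof}

Put $\mathbf b_v=b_1\cdots b_{n-1}$. For real $v$ let $e_v$ be the Euler class of
$\tilde\Gamma_Q\to\SL_n(\R)$, and put $\mathbf e=\prod_{v\text{ real}}2^{n/2}e_v$.
A \emph{tuple} is a family $\Phi=(\gamma_{is})$ in $\Hh$ with $2\leq i\leq n$ and
$1\leq s\leq d_i$.

\begin{defn}
The \emph{characteristic numbers} of a tuple are
\begin{align*}
\kappa_Q(\Phi)&=(n!)^{-\#Q}\int_{X_Q}\mathbf e\prod_{v\in Q}\mathbf b_v
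\prod_{i,s}u_i(\gamma_{is}),\\
\kappa'_Q(\Phi)&=(n!)^{-\#Q}\int_{Z_Q}\prod_{v\in Q}\mathbf b_v
\prod_{i,s}u'_i(\gamma_{is}).
\end{align*}
\end{defn}

They lie in $R$. They are additive in each entry, and alternating in the entries
of each weight $i$. If $r_2>0$, all $d_i$ are positive. In this case, if $\Phi_0$
is a tuple with the last entry of each weight omitted, $(\Phi_0,\gamma)$ denotes
the tuple obtained by filling all the gaps with $\gamma$.

\begin{prop}\label{relations}
\begin{enumerate}
\item If some entry of $\Phi$ is $\ff_v$ with $v\in Q$, then
$\kappa_Q(\Phi)=\kappa'_Q(\Phi)=0$.
\item Let $r_2>0$ and $Q'=Q\sqcup\{v\}$. There is a sign $\varepsilon$ such that
for all $\Phi_0$
\[ \kappa_{Q'}(\Phi_0,\tf_v)=\varepsilon\,\kappa_Q(\Phi_0,\ff_v),\qquad
\kappa'_{Q'}(\Phi_0,\tf_v)=\varepsilon\,\kappa'_Q(\Phi_0,\ff_v).\]
\end{enumerate}
\end{prop}
\begin{proof}
Classes of odd degree have square zero. So $\mathbf b_vb_j=0$ for all $j$, which
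gives (1). With $J=\det(y_{ij}-y_{in})_{i,\,j<n}$, Lemma \ref{local} gives
$\prod_iu_i(\tf_v)=J\mathbf a_v$ and $\prod_iu_i(\ff_v)=J\mathbf b_v$. Hence
\[ \mathbf b_v\prod_iu_i(\tf_v)=(-1)^{n-1}\mathbf a_v\prod_iu_i(\ff_v).\]
The factor $\mathbf a_v$ turns the integral over $X_{Q'}$ into an integral over
the fibre \eqref{fibre}. There the remaining classes come from $X_Q$, and the
covering has mass $n!$. This proves the first formula. The same computation
applies on $Z_{Q'}$, with locally constant $y_{ij}$ and Lemma \ref{fixed} (3).
The signs agree, since corresponding degrees and dimensions have the same parity.
\end{proof}

\subsection{The congruence}
For $v\mid\infty$ and $i\in I_v$ define $\pi_i:Y_v\to\Z_p$ by
$[\sigma]\mapsto\omega(\sigma)^{i-1}$. Let $V_v$ be the determinant of
$(\pi_i)_{i\in I_v}$ in the chosen basis. With $\omega_j=\omega(\sigma_j)$, it is
the unit
\[ V_v=\prod_{j<k}(\omega_k-\omega_j)\quad(v\text{ complex}),\qquad
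V_v=\prod_{j<k}(\omega_k^2-\omega_j^2)\quad(v\text{ real}).\]
Define $s_v\in(\Z/w)^*$ by $\tau_v(\zeta_w)^{s_v}=\exp(2\pi\sqrt{-1}/w)$, and put
\[ \eta=\prod_{v\mid\infty}\Big(V_v\prod_{i\in I_v}s_v^{1-i}\Big)\in(\Z/w)^*.\]
For $z\in Z_Q$ let $\Nh_z$ be the normal space of $\Xh^\iota$ in $\Xh$. It is an
oriented representation of $C$. Let $e(\Nh_z)\in H^*(C,\Z/w)$ be its Euler class.

\begin{lemma}\label{localization}
Suppose that $e(\Nh_z)=e$ is independent of $z$. Let $\alpha\in H^d_C(X_Q,\Z/w)$
restrict to $e\times\alpha'\in H^*(BC\times Z_Q,\Z/w)$, where $\alpha'$ is a class
of top degree on $Z_Q$. Then $\int_{X_Q}\alpha=\int_{Z_Q}\alpha'$ in $\Z/w$.
\end{lemma}
\begin{proof}
By \eqref{chart}, a point $z\in Z_Q$ has a $C$-stable neighbourhood
$W\times\Nh_z\times B$. Here $W$ is a ball in $Z_Q$, and $B$ is a profinite set
of mass $1$ with one fixed point. The equivariant Thom class of $W\times\Nh_z$,
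extended by zero, is a class on $X_Q$ of integral $1$. Its restriction to $Z_Q$
is $e\times[z]$, where $[z]$ is the class of the point. The classes $[z]$
generate the top cohomology of $Z_Q$. After subtracting we may therefore assume
$\alpha'=0$. Then $\alpha$ comes from $H^d_c((X_Q-Z_Q)/C,\Z/w)$, because the
action on the complement is free. Its integral is a multiple of $\#C=w$.
\end{proof}

\begin{thm}\label{smith}
For all $Q$ and all tuples $\Phi$,
\[ \eta\,\kappa_Q(\Phi)\equiv\pm\kappa'_Q(\Phi)\pmod w.\]
\end{thm}
\begin{proof}
We work modulo $w$. The integrand $\alpha$ of $\kappa_Q$ is an equivariant class.
We restrict it to the group $\Pi\times C$ of a component of $Z_Q$.

Let $t\in H^2(C,\Z/w)$ be the restriction of $x_\sigma$ for $\sigma=1$. Each
$x_\sigma$ vanishes on $\Pi$, since a character of a free abelian group has a
$w$-th root. So $x_\sigma=\omega(\sigma)t$ on $\Pi\times C$. The classes
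$k_\sigma(\gamma)$ vanish on $C$, because $\gamma$ fixes $\mu_{w^2}$. In
particular $\mathbf b_v$ comes from $\Pi$. Now
$\prod_\sigma(1+x_\sigma)=1-(-t)^n$. Dividing by $1+x_\sigma$, we see that the
$(i-1)$-st elementary symmetric function of the $x_{\sigma'}$ with
$\sigma'\neq\sigma$ is $(-x_\sigma)^{i-1}$. The Whitney formula gives
\[ u_i(\gamma)=\sum_\sigma(-x_\sigma)^{i-1}k_\sigma(\gamma)=(-t)^{i-1}u'_i(\gamma).\]
If $\alpha'$ is the integrand of $\kappa'_Q$ and $c=\sum_i(i-1)d_i$, we obtain
\[ \alpha|_{Z_Q}=\pm\,\mathbf e\,t^c\times\alpha'.\]
As $\alpha'$ has top degree, only the restriction of $\mathbf e$ to $C$ matters
here.

Next we compute $e(\Nh_z)$, one infinite place at a time. The topological Chern
class of $\tau_v:C\to\C^*$ is $t_v=s_v^{-1}t$, up to a sign which depends only on
conventions. At a complex place $\iota$ is conjugate to the diagonal embedding.
The normal space is the sum of the characters $\sigma_k/\sigma_j$ with $j<k$, so
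its Euler class is $\pm V_v\prod_{i\in I_v}t_v^{i-1}$.

At a real place suppose first that $\iota$ is the block diagonal embedding of
$\C^{n/2}$. Then $e_v=\prod_j\omega_jt_v$. The normal space is the sum of the
characters $\sigma_k/\sigma_j$ and $\sigma_k\sigma_j$ with $j<k$, and of the
$\sigma_j^2$. Its Euler class is
\[ \pm\,2^{n/2}e_v\,V_v\prod_{i\in I_v}t_v^{i-1}.\]
A general $\iota$ is conjugate to this one under $\mathrm{GL}_n(\R)$. A matrix
of negative determinant changes the sign of $e_v$ and, as $n$ is even, also the
orientation of $\Xh_v$. So the formula holds with the same sign for all $\iota$.

Altogether $e(\Nh_z)=\pm\eta\,\mathbf e\,t^c$, and on each component
$\eta\alpha$ restricts to $\pm e(\Nh_z)\times\alpha'$, with one sign for all
components. The proof of Lemma \ref{localization} treats the components
separately, so it applies with $e=e(\Nh_z)$ on the component of $z$. This gives
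the theorem.
\end{proof}

\section{Comparison with Kato's conjecture}\label{sect2}

\subsection{Zeta elements}\label{zeta}
Put
\[ M_i=\Z_p(i),\qquad M_i'=\Z_p(1)\otimes\omega^{i-1},\qquad
M=\bigoplus_iM_i,\qquad M'=\bigoplus_iM'_i.\]
The cocharacter group of $T$ is the degree zero part of $\Z[\Delta]$. The maps
$[\sigma]\mapsto\omega(\sigma)^{i-1}$ identify the Tate module of $T$ with $M'$.
Our generator of $\Z_p(1)$ gives isomorphisms of Galois modules
$M_i/w\cong M'_i/w$.

Let $L$ be $M$ or $M'$, and $L_i$ its summands. Write
$R\Gamma(L)=R\Gamma(\Oh_F[1/p],L)$. Let $Y(L)$ be the sum over $v\mid\infty$ of
the coinvariants of $\Gal(\C/F_v)$ on $L(-1)$. The \emph{fundamental line} is
\[ \Xi(L)={\det}^{-1}_{\Z_p}R\Gamma(L)\otimes{\det}^{-1}_{\Z_p}Y(L).\]
It commutes with reduction of the coefficients, so that $\Xi(M)/w=\Xi(M')/w$.

Let $\Eh$ be the group of units of $K$ of norm one over $F$. Put
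\[ H_\mot(M)=\bigoplus_iK_{2i-1}(F)\otimes\Q,\qquad H_\mot(M')=\Eh\otimes\Q.\]
Then $H_\mot(L)\otimes\Q_p=H^1(L)\otimes\Q_p$, and the other cohomology groups
are finite. For $M$ this is due to Borel and Soul\'e, see \cite{Weibel} VI.8. For
$M'$ it follows from Kummer theory and Assumption \ref{ass}, which give
\begin{equation}\label{kummer}
H^1(M')=\Eh\otimes\Z_p,\qquad \#H^2(M')=\text{the $p$-part of }h_K/h_F.
\end{equation}

Let $y_M$ be the generator of $\det Y(M)$ given by the elements
$(2\pi\sqrt{-1})^{i-1}$, $i\in I_v$, through the embeddings $\tau_v$. Let
$y_{M'}$ be the generator of $\det Y(M')$ given by the bases of the $Y_v$. The
definition of $\eta$ says
\begin{equation}\label{betti}
y_{M'}\equiv\pm\eta\,y_M\pmod w.
\end{equation}
The regulator of $M'$ is \eqref{dirichlet}. The regulator of $M$ is Beilinson's,
followed by the projection from invariants to coinvariants of complex
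conjugation. So its coordinate at $(v,i)$ is $[F_v:\R]/(2\pi\sqrt{-1})^{i-1}$
times the Beilinson regulator at $\tau_v$. For a basis $x$ of $\det H_\mot(L)$
let $\Reg(x)\in\R^*$ be the determinant of the regulator in these coordinates.
Finally put
\[ \zeta^*(M)=\prod_i\zeta_F^*(1-i),\qquad\zeta^*(M')=\zeta_K^*(0)/\zeta_F^*(0),\]
where the star denotes the leading Taylor coefficient and the Euler factors above
$p$ are removed.

\begin{defn}
The \emph{zeta element} of $L$ is
\[ z(L)=\frac{\zeta^*(L)}{\Reg(x)}\;x\otimes y_L^{-1}\in\Xi(L)\otimes\Q_p.\]
\end{defn}

The coefficient is rational by the theorems of Borel and Dirichlet. We write
$\zeta_S^*(L)$ and $z_S(L)$ when all Euler factors in $S$ are removed. For
$v\in S$ prime to $p$, the number $q_v$ is congruent modulo $w$ to a primitive
$n$-th root of unity in $\Z_p$. The factors removed at $v$ are therefore
congruent units:
\begin{equation}\label{euler}
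\prod_i(1-q_v^{i-1})\equiv n\pmod w .
\end{equation}

\subsection{The fundamental class of $X$}
The construction of Section \ref{numbers} also works with motivic Chern classes
\cite{Gillet}. It gives elements of $H^{2i-1}(X,\Q)\otimes K_{2i-1}(F)$, whose
\'etale and Deligne realizations are the corresponding components of the Chern
classes in those theories. For a linear form $\phi$ on $K_{2i-1}(F)\otimes\Q$
let $u_i(\phi)\in H^{2i-1}(X,\Q)$ be the contraction. The alternating form
\[ (\phi_{is})\mapsto\int_X\mathbf e\prod_{i,s}u_i(\phi_{is})\]
defines an element $[X]\in\det H_\mot(M)$.

\begin{prop}\label{volume}
One has $[X]\otimes y_M^{-1}=\pm\nu\,z_S(M)$.
\end{prop}
\begin{proof}
We have to show $\Reg([X])=\pm\nu\zeta_S^*(M)$. Let $\Omega$ be a generator of the
invariant forms of top degree on $\SL_n/\Z$, transported to $G$. The volume of
$\SL_n(\Oh_v)$ is $\prod_i(1-q_v^{-i})$. For $v\in S$ the volume of $G(F_v)$ is
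this number divided by $\prod_i(q_v^{i-1}-1)$. The Tamagawa number of $G$ is $1$
(\cite{Weil} Chapter III). With strong approximation and the functional equation
we get
\begin{equation}\label{tam}
\int_{\Gamma\backslash G(F\otimes\R)}\prod_{v\mid\infty}|\Omega|_v
=\nu\,|\zeta_S^*(M)|\prod_{v\mid\infty}\prod_ig_{v,i}.
\end{equation}
Here $|\Omega|_v=|\Omega\wedge\bar\Omega|$ at complex places, and $g_{v,i}$ is
\[ \frac{(2\pi)^{2i-1}}{((i-1)!)^2},\qquad\frac{(2\pi)^i}{2(i-1)!},\qquad
\frac{2(2\pi)^{i-1}}{(i-1)!}\]
for $v$ complex, for $v$ real and $i$ even, and for $v$ real and $i$ odd.

Let $\theta_i$ be the bi-invariant holomorphic form on $\SL_n(\C)$ representing
the transgression of $c_i$. We use three facts.

(a) Pulled back to the group, the Deligne Chern class divided by
$(2\pi\sqrt{-1})^{i-1}$ is represented, up to a fixed sign, by
$2\pi\operatorname{Im}\theta_i$. This is the description of Beilinson's regulator
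in Lie algebra cohomology, \cite{Burgos} Chapter 10.

(b) On a compact connected Lie group of rank $l$, let $f_1,\dots,f_l$ be
generating invariant polynomials. The integral of the product of their
transgressions is, up to sign, their Jacobian in a basis of the cocharacter
lattice, divided by the product of the positive roots. This is seen by pulling
back along the map in Weyl's integration formula. The value is $1$ for
$c_2,\dots,c_n$ on $\SU(n)$. It is $2^{m-1}$ for $p_1,\dots,p_{m-1},\Pf$ on
$\SO(2m)$.

(c) The volume of $\SU(n)$ for $|\Omega|$ is $\prod_i(2\pi)^i/(i-1)!$, see
\cite{Mac}. Hence
\[ \Big|\prod_i\theta_i\Big|=|\Omega|\prod_i\frac{(i-1)!}{(2\pi)^i}.\]

We now rewrite $\Reg([X])$ as an integral over $\Gamma\backslash G(F\otimes\R)$.
At a complex place, $\prod_i\operatorname{Re}\theta_i$ has integral $\pm1$ along
the fibre $\SU(n)$. So this place contributes the density
\[ \Big|\prod_i\operatorname{Re}\theta_i\wedge4\pi\operatorname{Im}\theta_i\Big|
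=(2\pi)^{n-1}\Big|\prod_i\theta_i\wedge\bar\theta_i\Big|
=|\Omega|_v\prod_ig_{v,i}^{-1}.\]

At a real place put $n=2m$. The form $\theta_i$ is real for even $i$ and
imaginary for odd $i$. Up to sign and an exact form, $\theta_{2j}$ is the
Chern--Simons form $\mathrm{cs}(p_j)$ of the canonical connection on
$\SL_n(\R)\to\Xh_v$. Indeed, the difference is represented by an invariant form
on $\Xh_v$ which has odd degree and is fixed by the Cartan involution, and such a
form is zero. Moreover $p_m=\Pf^2$, so $\mathrm{cs}(p_m)$ is
$\Pf\wedge\mathrm{cs}(\Pf)$ up to an exact form (\cite{CS} Section 3). By (b), the
integral of $\prod_{i\text{ even}}\theta_i$ along the fibre $\SO(n)$ is
$\pm2^{m-1}e_v$. So this place contributes
\[ 2(2\pi)^{m-1}\Big|\prod_i\theta_i\Big|=|\Omega|_v\prod_ig_{v,i}^{-1}.\]

By \eqref{tam} we get $\Reg([X])=\pm\nu|\zeta_S^*(M)|$. As $\#S$ is even, the sign
of $\zeta_S^*(M)$ depends only on $n,r_1,r_2$.
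\end{proof}

\subsection{The fundamental class of $Z$}
The fundamental groups of the components of $Z$ have finite index in $\Eh$. The
sum of their fundamental classes is an element $[Z]\in\det H_\mot(M')$.

\begin{prop}\label{torus}
The element $z_S(M')$ generates $\Xi(M')$, and
\[ [Z]\otimes y_{M'}^{-1}=\frac\nu n\,z_S(M').\]
\end{prop}
\begin{proof}
Let $\mathcal A$ be the group of pairs $(\mathfrak A,a)$, with $\mathfrak A$ a
fractional ideal of $\Oh_{K,S}$ and $a\in F^*$ a generator of $N\mathfrak A$,
modulo the pairs $((y),Ny)$ with $y\in K^*$. The primes in $S$ do not split, so
there is an exact sequence
\[ 1\to\Eh\to\Oh_{K,S}^*\to\Oh_{F,S}^*\to\mathcal A\to
\mathrm{Cl}(\Oh_{K,S})\to\mathrm{Cl}(\Oh_{F,S})\to1.\]
The divisors of degree zero on the places of $K$ above $S$ and $\infty$ map onto
those of $F$, with kernel $\bigoplus_vY_v$. The class number formulas for $K$ and
$F$ therefore give
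\[ z_S(M')=\frac{\#\mathcal A}{\#\Eh_\tors}\;x\otimes y_{M'}^{-1},\]
where $x$ is the generator of $\det(\Eh/\Eh_\tors)$ with $\Reg(x)>0$. Together
with \eqref{kummer} this proves the first claim. It is a case of the Bloch--Kato
formula for tori \cite{HK}.

Let $\Dh^1=\Dh\cap G(F)$. We count the embeddings $\Oh_K\to\Dh$ up to conjugation
by $\Dh^1$. Every embedding of $K$ has the form $y\mapsto g^{-1}yg$ with
$g\in K^*\backslash D^*$. The reduced norm $D^*\to F^*$ is onto. By strong
approximation, $D^*/\Dh^1$ is thus the set of finite ideles of $D$ with reduced
norm in $F^*$, modulo $\prod_v\Dh_v^1$.

At $v\in S$ integrality is automatic, and $D_v^*/\Dh^1_v=F_v^*$. At $v\notin S$
it means $g_v\in K_v^*\Dh_v^*$. Modulo $\Dh_v^1$, such a $g_v$ is the same as a
fractional ideal of $K_v$ together with a generator of its norm. Hence the
conjugacy classes correspond to the elements of $\mathcal A$.

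The embedding is normalized if and only if $n\mid\ord_\lambda(a)$. The
homomorphism $\ord_\lambda:\mathcal A\to\Z/n$ is onto. Indeed, if $D$ is written
as a cyclic algebra for $K/F$ with parameter $a$, then $a$ is a local norm outside
$S$ and $\ord_\lambda(a)$ is prime to $n$. So there are $\#\mathcal A/n$
normalized classes. Each has centralizer $\Eh$. It splits into $\nu/[\Eh:\Pi]$
classes under $\Gamma$, each of which contributes $[\Eh:\Pi]\,x/\#\Eh_\tors$ to
$[Z]$.
\end{proof}

\subsection{Selmer groups}
For $v\in S$ the character $\omega^{i-1}$ is not trivial on the decomposition
group. Hence $H^2(F_v,L_i/p^a)=0$ for all $a$, and for $v\nmid p$ all local
cohomology is unramified. In particular $R\Gamma(L_i)=R\Gamma(\Oh_S,L_i)$. Put
\[ \Ch_Q(L_i)=\mathrm{Cone}\big(R\Gamma(\Oh_{SQ},L_i)\to
R\Gamma(F_\lambda,L_i)\big)[-1].\]
By the choice of $\lambda$ we have $H^0(F,L_i/p^a)=H^0(F_\lambda,L_i/p^a)$, and
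$w$ kills $H^1(F_\lambda,L_i/p^a)$. So $\Ch_Q(L_i)$ is represented by two free
$\Z_p$-modules in degrees $1$ and $2$. By Tate's Euler characteristic formula
their ranks differ by $d_i$. Put
\begin{align*}
H_Q(L_i)&=H^1(\Ch_Q(L_i)\otimes R)
=\ker\big(H^1(\Oh_{SQ},L_i/p^N)\to H^1(F_\lambda,L_i/p^N)\big),\\
\Sel_Q(L_i)&=\{x\in H_Q(L_i):x(\ff_v)=0\text{ for all }v\in Q\}.
\end{align*}
At $v\in Q$ the local duality pairing is a unit times
$x(\ff_v)y(\tf_v)-x(\tf_v)y(\ff_v)$. The dual Selmer group $\Sel^*_Q(L_i)$ thus
consists of the classes $y$ of the Cartier dual which are unramified outside
$S\cup Q$, trivial at $S-\{\lambda\}$, and satisfy $y(\ff_v)=0$ for $v\in Q$.

The $p^a$-torsion of each of these three groups is the corresponding group for
$L_i/p^a$. For the first two this follows from the shape of $\Ch_Q$. For the third
it holds because $\F_p(1-i)$ has no invariants, globally or at $v\in S$. In
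particular $\Sel_Q^*(L_i)[p]$ is the same for $M$ and $M'$.

\begin{lemma}\label{structure}
\begin{enumerate}
\item As abstract groups, $\Sel_Q(L_i)\cong R^{d_i}\oplus\Sel^*_Q(L_i)$.
\item If $\Sel_Q^*(L_i)=0$, then $H_Q(L_i)$ is free of rank $d_i+\#Q$, and
$\Ch(L_i)\otimes R$ is represented by the map $H_Q(L_i)\to R^Q$,
$x\mapsto(x(\tf_v))_v$.
\item Restriction to $\Hh$ is injective on $H_Q(L_i)$ and on $\Sel^*_Q(L_i)$.
Every linear form on $H_Q(L_i)$ is evaluation at an element of $\Hh$.
\end{enumerate}
\end{lemma}
\begin{proof}
The Greenberg--Wiles formula (see \cite{MR} Section 2.3) gives
\[ \#\Sel_Q(L_i)[p^a]=p^{ad_i}\,\#\Sel_Q^*(L_i)[p^a]\qquad(a\leq N).\]
Here the term at $\lambda$ cancels the global invariants, the places above $p$
and $\infty$ contribute $p^{ad_i}$, and all other terms are $1$. This proves (1).

Relaxing the conditions at $Q$ adds $\#Q$ to the exponent, which gives the rank
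in (2). The cone of $\Ch\otimes R\to\Ch_Q\otimes R$ has cohomology $R^Q$ in
degrees $1$ and $2$. The map $H^2(\Ch_Q\otimes R)\to R^Q$ is onto, and it is
bijective by the Euler characteristic. This proves (2).

For (3) it suffices to consider $p$-torsion. The group
$H^1(F(\mu_{p^N})/F,\F_p(j))$ vanishes unless $n\mid j$. If $n\mid j$, it injects
into the local cohomology at $\lambda$. The last claim follows by duality.
\end{proof}

Let $m$ be the largest of the dimensions of the $\Sel^*_\emptyset(L_i)[p]$. It
does not depend on $N$.

\begin{lemma}\label{primes}
Let $r_2>0$. There are sets $Q_j=\{v_1,\dots,v_j\}$, $0\leq j\leq m$, such that
for all $i$ and both choices of $L$:
\begin{enumerate}
\item evaluation at $\ff_{v_{j+1}}$ maps $\Sel_{Q_j}(L_i)$ onto $R$ for $j<m$;
\item $\Sel^*_{Q_m}(L_i)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $Q_j$ is chosen. As $d_i>0$, each $\Sel_{Q_j}(L_i)$ contains an
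element of order $p^N$. Multiply it by $p^{N-1}$. Also pick a non-zero element in
each $\Sel_{Q_j}^*(L_i)[p]$ which is not zero. On $\Hh$ these classes become
non-zero equivariant homomorphisms to modules $\F_p(k)$, and each $k$ modulo $n$
occurs at most three times. Their joint image is the sum of its
$\Delta$-eigenspaces, and a vector space over $\F_p$ is not a union of three
proper subspaces. By Chebotarev's theorem there is a new prime $v$, split in
$F(\mu_{p^N})$, such that none of these classes vanishes at $\ff_v$. Put
$v_{j+1}=v$. Then (1) holds.

Let $y\in\Sel^*_{Q_{j+1}}(L_i)[p]$, and let $x\in\Sel_{Q_j}(L_i)[p]$ be the chosen
class. Reciprocity gives $x(\ff_v)y(\tf_v)=0$. So $y$ is unramified at $v$, and
lies in the kernel of $\ff_v$ on $\Sel^*_{Q_j}(L_i)[p]$. Hence the dimension drops
if it was positive and stays zero otherwise. This gives (2).
\end{proof}

Choose generators $\beta_i^L$ of $\det^{-1}\Ch(L_i)$ with
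$\beta_i^M\equiv\beta_i^{M'}\bmod w$, and put $\beta^L=\bigotimes_i\beta_i^L$.
After inverting $p$ we view $\beta^L$ in $\det H_\mot(L)\otimes\Q_p$. Define
$\delta,\delta'\in\Q_p$ by
\[ [X]=\delta\beta^M,\qquad[Z]=\delta'\beta^{M'}.\]

\begin{prop}\label{divide}
Let $r_2>0$. Then $\delta,\delta'\in\Z_p$. For large $N$ there are $Q$, a tuple
$\Phi$ and $u\in(\Z/w)^*$ such that
\[ \kappa_Q(\Phi)\equiv u\delta,\qquad\kappa'_Q(\Phi)\equiv u\delta'\pmod w.\]
\end{prop}
\begin{proof}
We write the argument for $M$. It is the same for $M'$, with the same signs. Take
$Q=Q_m$ from Lemma \ref{primes}, and let $P_i$ be the dual of $H_Q(M_i)$. By Lemma
\ref{structure}, $\beta_i^M$ reduces to a volume form $\beta_i$ on the free module
$P_i$, and $\Hh$ maps onto $P_i$. For a tuple $\Phi$ with entries $\Phi_i$ in
weight $i$, put
\[ B_j(\Phi)=\prod_i\beta_i(\Phi_i,\ff_{v_1},\dots,\ff_{v_j},
\tf_{v_{j+1}},\dots,\tf_{v_m}).\]
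The quotient $P_{ij}$ of $P_i$ by the last $m$ arguments is the dual of
$\Sel_{Q_j}(M_i)$. Call a function of tuples a \emph{$j$-form} if it comes from a
linear form on $\bigotimes_i\bigwedge^{d_i}P_{ij}$. Clearly $B_j$ is a $j$-form. So
is $w\kappa_{Q_j}$, by \eqref{soule} and Proposition \ref{relations} (1), because
$w$ kills $H^1(F_\lambda,M_i/p^N)$. For $M'$ the Kummer map of $T$ replaces
\eqref{soule}.

Every $j$-form $\psi$ satisfies
\begin{equation}\label{cramer}
\psi(\Phi)B_j(\Psi)=\psi(\Psi)B_j(\Phi).
\end{equation}
It suffices to check this in one weight. Let $\rho$ stand for the last $m$
arguments. Cramer's rule expands $\beta_i(\Psi_i,\rho)\bigwedge\Phi_i$ in the
wedge products of $d_i$ of the vectors $(\Psi_i,\rho)$. Modulo $\rho$ only the
term $\beta_i(\Phi_i,\rho)\bigwedge\Psi_i$ remains.

Next, there is an integer $c$ independent of $N$ with $p^c\delta\in\Z_p$ and
\begin{equation}\label{start}
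p^c\kappa_\emptyset=\varepsilon_0\,(p^c\delta)B_0
\end{equation}
for a sign $\varepsilon_0$. Indeed, let $x_{is}$ be a basis of $H^1(\Ch(M_i))$.
For a two-term complex of free modules, contraction with the differential maps the
inverse determinant to alternating forms on the dual of $H^1$, compatibly with
quasi-isomorphisms and base change. So if $\beta^M=b\bigwedge x_{is}$, then
$B_0(\Phi)$ is $b\prod_i\det(x_{is}(\gamma_{it}))$ up to sign. On the other hand,
a fixed multiple of the $p$-adic Chern map on $H_{2i-1}(X,\Z)$ has the form
$\sum_s\vartheta_{is}\otimes x_{is}$ with $\vartheta_{is}\in H^{2i-1}(X,\Z_p)$.
The same multiple of $u_i(\gamma)$ differs from $\sum_sx_{is}(\gamma)\vartheta_{is}$
by an element of $\mathrm{Ext}(H_{2i-2}(X,\Z),R)$, whose exponent is bounded. With
the definition of $[X]$ this proves \eqref{start}.

Let $h=\prod_i\#H^2(\Ch(M_i))$. The values of $B_j$ generate the ideal
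$\mathfrak b_j=\prod_i\mathrm{Fitt}_{d_i}(P_{ij})$, and $\mathfrak b_0=hR$. Let
$v=v_{j+1}$. By Lemma \ref{primes} (1), $\ff_v$ generates a free direct summand of
each $P_{ij}$. Hence
$\mathrm{Fitt}_{d_i-1}(P_{ij}/\ff_v)=\mathrm{Fitt}_{d_i}(P_{ij})$, and some value
$B_j(\Phi_0,\ff_v)$ generates $\mathfrak b_j$. Put $\Psi=(\Phi_0,\tf_v)$. Then
\[ B_{j+1}(\Psi)=(-1)^{n-1}B_j(\Phi_0,\ff_v).\]
By induction $h\in\mathfrak b_j$ for all $j$, and $B_{j+1}(\Psi)$ divides $h$.

Put $\psi_j=p^c\kappa_{Q_j}-\varepsilon_j(p^c\delta)B_j$. By Proposition
\ref{relations} (2) we can choose the signs $\varepsilon_j$ recursively so that
$\psi_{j+1}(\Psi)$ and $\psi_j(\Phi_0,\ff_v)$ agree up to sign. Applying
\eqref{cramer} to $w\psi_{j+1}$, we get $(wh)^j\psi_j=0$ by induction on $j$. The
numbers $c,w,h,m$ do not depend on $N$.

Finally the $P_{im}$ are free of rank $d_i$, so there is a tuple $\Phi$ for which
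$u=\varepsilon_mB_m(\Phi)$ is a unit. For large $N$ the equation
$(wh)^m\psi_m(\Phi)=0$ forces $\delta\in\Z_p$ and
$\kappa_Q(\Phi)\equiv u\delta\bmod w$. The complex in Lemma \ref{structure} (2)
reduces modulo $w$ to a complex defined by $L_i/w$ alone. As
$\beta_i^M\equiv\beta_i^{M'}$, the same $\Phi$ gives the same $u$ modulo $w$ for
$M'$.
\end{proof}

\subsection{The Kummer congruence}

\begin{thm}\label{main}
Let $F$ be a number field and $p$ an odd prime satisfying Assumption \ref{ass},
for example any odd prime unramified in $F$. Then the zeta element $z(M)$ of
$\Z_p(2)\oplus\dots\oplus\Z_p(n)$ generates $\Xi(M)$, and
\[ z(M)\equiv\pm z(M')\qquad\text{in }\Xi(M)/w=\Xi(M')/w.\]
The sign depends only on $n$ and the signature of $F$.
\end{thm}
\begin{proof}
First let $r_2>0$. Theorem \ref{smith} and Proposition \ref{divide} give
$\eta\delta\equiv\pm\delta'\bmod w$.

The complex $R\Gamma(F_\lambda,L)$ is represented by $1-\Fr_\lambda:L\to L$. This
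trivializes its determinant and gives an isomorphism
$\det^{-1}\Ch(L)\cong\det^{-1}R\Gamma(L)$ compatible with reduction modulo $w$.
Let $b^L$ be the image of $\beta^L$, so that $b^M\equiv b^{M'}$. In
$\det H_\mot(L)\otimes\Q_p$ we have $\beta^L=\pm\det(1-\Fr_\lambda|L)\,b^L$. These
determinants are
\[ \prod_i(1-q_\lambda^i)=\nu n'\qquad\text{and}\qquad
\prod_i\big(1-q_\lambda\,\omega(\Fr_\lambda)^{i-1}\big)=\nu,\]
where $n'=\prod_i(1-q_\lambda^{i-1})\equiv n$ by \eqref{euler}. Propositions
\ref{volume} and \ref{torus} now read
\[ z_S(M)=\pm n'\delta\;b^M\otimes y_M^{-1},\qquad
z_S(M')=\pm n\delta'\;b^{M'}\otimes y_{M'}^{-1}.\]
By \eqref{betti} we get $z_S(M)\equiv\pm z_S(M')$. The right side is a generator,
hence so is the left. By \eqref{euler} we may drop the index $S$.

Now let $F$ be totally real. By weak approximation for quintic polynomials there
is a Galois extension $E/F$ with group $\mathfrak S=S_5$, in which the primes above
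$p$ split completely and every complex conjugation is a transposition. For a
proper subgroup $H$ the field $E^H$ has a complex place and satisfies Assumption
\ref{ass}, with the same $n$ and $w$. So the theorem holds for $E^H$.

By a theorem of Dress there is an integral combination of sets $\mathfrak S/H$,
with $H$ solvable, on which every solvable subgroup has exactly one fixed point. By
Conlon's theorem, permutation lattices over $\Z_p$ are isomorphic if their sets
have the same number of fixed points under all solvable subgroups (for both see
\cite{CR} \S\S80--81). Approximating such an isomorphism, we obtain proper
subgroups $H_a,H'_b$ with
\[ \Z_{(p)}\oplus\bigoplus_a\Z_{(p)}[\mathfrak S/H_a]\cong
\bigoplus_b\Z_{(p)}[\mathfrak S/H'_b].\]
Tensor this with $M$ and $M'$. By Shapiro's lemma it induces isomorphisms on
\'etale and motivic cohomology and on the modules $Y$. They respect the regulators
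and the identification of $M/w$ with $M'/w$, and the products of the zeta functions
on the two sides agree. So the ratio of the two zeta elements, taken in
$\Q_p^*/(1+w\Z_p)$, is for $F$ the alternating product of the ratios for the fields
$E^{H'_b}$ and $E^{H_a}$. The signatures of these fields depend only on $r_1$. This
proves the theorem.
\end{proof}

\begin{example}
Suppose that $h_K/h_F$ is prime to $p$. Then $H^2(\Ch(L))=0$, and $H^1(\Ch(L))$ maps
isomorphically onto $H^1(L)$ modulo torsion. Choose $x_L\in\det H_\mot(L)$
generating the determinant of this lattice, and let $x_M\equiv a\,x_{M'}\bmod w$.
Thus $a$ is the determinant of the map from $K$-groups to units modulo $w$-th powers
given by Chern characters. The theorem becomes a congruence of $p$-adic units,
\[ n\,a\,\eta\;\frac{w\,\zeta^*(M)}{\Reg(x_M)}\equiv
\pm\frac{w\,\zeta^*(M')}{\Reg(x_{M'})}\pmod w.\]
For $F=\Q$ and $p=3$ the two sides are $2\cdot3\cdot(1-3)\zeta(-1)=1$ and
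$3\cdot\frac13=1$.
\end{example}

\begin{rem}\label{limits}
Kato's conjecture predicts a congruence between $M_i$ and $M_i'$ for each $i$. We
have proved only their product. In general the zeta element of a single $M'_i$ cannot
even be defined over a number field without Stark's conjecture for $\omega^{i-1}$. We
have also not computed the sign, and the method does not cover primes above $p$ with
more than one extension to $K$.
\end{rem}

\end{document}
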